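\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\rk}{rk}
\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\D}{\mathbf D}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\renewcommand{\phi}{\varphi}

\begin{document}
\title{The identity component of a $2$-local compact group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the classification of $2$-compact groups to the $2$-local compact groups of Broto--Levi--Oliver, whose loop spaces need not have finite cohomology. We prove that every $2$-local compact group has a root datum over the $2$-adic integers and an identity component, and that this component is a product of a compact connected Lie group and copies of $DI(4)$. As consequences we classify the connected $2$-local compact groups and the infinite simple ones. The main new tool is a generation theorem: all fusion comes from the normalizer of the maximal torus and from explicit automorphisms of order three.
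\end{abstract}

\maketitle

\section{Introduction}

In this paper we show that the classification of connected $2$-compact groups survives when the finiteness condition on the loop space is replaced by the axioms for a saturated fusion system.

A \emph{$p$-local compact group} \cite{BLO07} is a triple $(S,\F,\cL)$. Here $S$ is an extension of a finite $p$-group by a normal subgroup $T\cong(\Z/p^\infty)^r$, the category $\F$ is a saturated fusion system over $S$, and $\cL$ is a centric linking system. Since $\cL$ exists and is unique \cite{LL15}, we denote the triple by $\F$. Its classifying space is $B\F=|\cL|^\wedge_p$ and its Weyl group is $W=\Aut_\F(T)$. Every $p$-compact group $X$ gives an example $\F_X$ with $B\F_X\simeq BX$. Finite groups, compact Lie groups and linear torsion groups in characteristic different from $p$ also give examples. An element or subgroup of $S$ is \emph{toral} if it is $\F$-conjugate into $T$, and $\F$ is \emph{connected} if every element of $S$ is toral.

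Our main result has no hypothesis beyond $p=2$.

\begin{thm}\label{main}
Let $\F$ be a $2$-local compact group. The toral elements of $S$ form a subgroup $S^0$ of finite index, and $\F$ has a normal subsystem $\F^0$ over $S^0$ with
$$B\F^0\simeq BG^\wedge_2\times BDI(4)^s$$
for a compact connected Lie group $G$ and some $s\ge0$. Every normal subsystem of $\F$ over a subgroup containing $T$ contains $\F^0$. Moreover $\F^0=\F$ if and only if $\F$ is connected and $W$ is generated by reflections.
\end{thm}

For $\F=\F_X$ with $X$ connected, this is the classification announced in \cite{Gro05} and proved by Andersen--Grodal \cite{AG09} and M{\o}ller \cite{Mol07}. For $2$-local compact groups, the closest earlier results are those of Gonz\'alez \cite{Gon}, who treats the case where $T$ has rank one, and of Oliver--Ruiz \cite{OR}, who treat simple systems in which $S$ has an abelian subgroup of index two. The restriction on the prime is necessary. For every odd $p$, Gonz\'alez--Lozano--Ruiz \cite{GLR} construct infinite simple $p$-local compact groups which come neither from compact Lie groups nor from $p$-compact groups.

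Root data give a sharper statement. A \emph{$\Z_2$-root datum} $\D=(W^0,L,\{\Z_2b_\sigma\})$ consists of a $\Z_2$-lattice $L$, a finite reflection group $W^0\le\Aut(L)$, and a $W^0$-equivariant family of rank one submodules $\Z_2b_\sigma\supseteq(1-\sigma)L$ indexed by the reflections of $W^0$ \cite{DW05,AG09}. One puts $\Out(\D)=\Aut(\D)/W^0$. In Section~\ref{sec:roots} we attach to every $\F$ a root datum $\D_\F$, with $L=\Hom(\Z/2^\infty,T)$ and $W^0\trianglelefteq W\le\Aut(\D_\F)$.

\begin{thm}[Classification of connected $2$-local compact groups]\label{conn}
For every $\F$, the subsystem $\F^0$ is the fusion system of the connected $2$-compact group with root datum $\D_\F$. The assignment $\F\mapsto(\D_\F,W/W^0)$ is a bijection from isomorphism classes of connected $2$-local compact groups to isomorphism classes of pairs $(\D,\Gamma)$, where $\D$ is a $\Z_2$-root datum and $\Gamma\le\Out(\D)$ is finite of odd order.
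\end{thm}

A fusion system is \emph{simple} if it has no proper nontrivial normal subsystem. Solomon conjectured that the Benson--Solomon systems, the finite relatives of $DI(4)$, are the only exotic simple fusion systems over finite $2$-groups \cite{SS08}. We obtain the infinite counterpart of this conjecture.

\begin{thm}[Infinite simple $2$-local compact groups]\label{simple}
The simple $2$-local compact groups with $S$ infinite are exactly the fusion systems of $DI(4)$ and of the center-free simple compact connected Lie groups.
\end{thm}

These results rest on a description of all the fusion in $\F$. To each reflection $\sigma\in W^0$ induced by an element of $S$ we attach two commuting subgroups $K_\sigma$ and $D_\sigma$ of $S$. In a Lie group they would be the parts of $S$ lying in the corresponding copy of $\mathrm{SU}(2)$ or $\mathrm{SO}(3)$ and in its centralizer. They determine certain automorphisms of order three, which we call Cayley automorphisms (Definition~\ref{cayleydef}).

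\begin{thm}[Generation]\label{gen}
Every $2$-local compact group $\F$ is generated by $N_\F(T)$ and its Cayley automorphisms. In particular it is determined by $N_\F(T)$ and the pairs $(K_\sigma,D_\sigma)$.
\end{thm}

The quotient $\F/S^0$ can be any saturated fusion system over a finite $2$-group. We do not classify these, and outside the connected case we do not determine which extensions occur.

\subsubsection*{Outline of the proof and related work}
Section~\ref{sec:roots} constructs the root datum, and Section~\ref{sec:gen} proves Theorem~\ref{gen} by induction on the number of reflections. Section~\ref{sec:N} builds a maximal torus normalizer from the $K_\sigma$, defines $\F^0$, and shows that $\F^0$ depends only on $\D_\F$. In Section~\ref{sec:proofs} we apply this both to $\F$ and to a $2$-compact group with the same root datum. This identifies $\F^0$ and proves that it is saturated.

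The idea of classifying by a torus normalizer together with root subgroups is from \cite{DW05,AG08}, and the induction is modelled on the induction over centralizers in \cite{AGMV,AG09}. The proof of the braid relations is that of Tits \cite{Tits}. Cayley automorphisms imitate the Cayley transforms of real Lie theory, and quaternion subgroups play a similar role for finite fusion systems in \cite{Asc21}. From the classification of $2$-compact groups we use only the existence half: every $\Z_2$-root datum belongs to some $G^\wedge_2\times DI(4)^s$ (see \cite{DW93} and \cite[\S8]{AG09}).

\section{Recollections on fusion systems}

From now on $p=2$. We use the terminology of \cite{BLO07,BLO14}, and the words ``morphism'' and ``conjugate'' refer to $\F$ unless we say otherwise. We write $P_0$ for the largest divisible subgroup of $P\le S$, and $W_S=\Aut_S(T)$, a Sylow $2$-subgroup of $W$. A morphism whose domain contains $T$ maps $T$ onto itself, so lies in $N_\F(T)$. The groups $P$ and $\Aut_\F(P)$ are locally finite, so the usual facts on coprime action apply. We need the following.

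\begin{itemize}
\item[(F1)] If $P$ is fully normalized and $P'$ is conjugate to $P$, some morphism $N_S(P')\to N_S(P)$ carries $P'$ to $P$. The analogous statement holds for centralizers. If $P$ is fully normalized, then $N_\F(P)$ and $N_\F(P)/P$ are saturated. See \cite[\S\S1--2]{BLO14} and \cite[\S1]{BLO24}.

\item[(F2)] Every morphism is a composite of restrictions of automorphisms of fully normalized centric radical subgroups, and these subgroups form finitely many conjugacy classes \cite[3.5, 3.6]{BLO07}.

\item[(F3)] The group $W$ is finite, every morphism between subgroups of $T$ is the restriction of an element of $W$, and fully centralized toral subgroups lie in $T$ \cite[2.4]{BLO07}. So if $A$ is toral, some morphism $N_S(A)\to S$ carries $A$ into $T$. It follows that $AC_T(A)_0$ is toral, and that $A\le T$ if $A$ centralizes $T$. Also, $A\le T$ is fully centralized if and only if $W_S$ contains a Sylow $2$-subgroup of $C_W(A)$.

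\item[(F4)] An element of $\Aut_\F(P)$ which is trivial on $B\trianglelefteq P$ and on $P/B$ has $2$-power order. If $B$ is $\Aut_\F(P)$-invariant, these elements form a normal $2$-subgroup. It lies in $\Aut_S(P)$ if $P$ is fully normalized, and in $\Inn(P)$ if $P$ is radical. Suppose further that $P$ is centric radical and normalizes $R\le S$, and that $N_R(P)$ acts trivially on $B$ and $P/B$. Then $N_{RP}(P)=P$, so $R\le P$ by \cite[1.8]{BLO07}.

\item[(F5)] Let $A$ be centric. Then $\Aut_\cL(A)/Z(A)=\Aut_\F(A)$, and $N_S(A)$ is a subgroup of $\Aut_\cL(A)$, of finite odd index if $A$ is fully normalized. Restriction of morphisms of $\cL$ to centric subgroups is well defined and injective. For $A\trianglelefteq P$, the morphisms $P\to S$ carrying $A$ to $A'$ are the conjugations by those $\psi\in\Iso_\cL(A,A')$ with $\psi P\psi^{-1}\le N_S(A')$. See \cite[Appendix]{BLO14}.
\end{itemize}

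As in \cite[Def.~1.4]{OR}, a saturated subsystem $\E$ over a strongly closed subgroup $R$ is \emph{normal} if three conditions hold. First, $\Aut_\F(R)$ preserves $\E$ (invariance). Second, each morphism between subgroups of $R$ is a morphism of $\E$ followed by an element of $\Aut_\F(R)$ (Frattini). Third, each element of $\Aut_\E(R)$ extends to some $\alpha\in\Aut_\F(RC_S(R))$ with $[\alpha,C_S(R)]\le Z(R)$ (extension). The first two imply $\Aut_\E(P)\trianglelefteq\Aut_\F(P)$ for all $P\le R$.

\begin{lemma}\label{closed}
Let $B\le A\le T$, with $B$ strongly closed and $[A,S]\le B$. Then every centric radical subgroup $P$ contains $A$. In particular $B$ is normal in $\F$.
\end{lemma}

\begin{proof}
The group $N_B(P)$ acts trivially on $P\cap B$ and $P/(P\cap B)$, so $B\le P$ by (F4). Then $A$ normalizes $P$ and acts trivially on $B$ and $P/B$, so $A\le P$. The last claim follows from (F2).
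\end{proof}

\begin{lemma}\label{rigid}
Suppose $S$ has normal subgroups $K\cong(D_{2^\infty})^n$ and $D$ such that the toral involutions of $S$ are the involutions of $K$, and $C_S(V)=V\times D$ for each elementary abelian $V\le K$ of rank $2n$. If $P\cap K$ is such a subgroup $V$, then every $\gamma\in\Aut_\F(P)$ which is trivial on $V$ and $P/V$ is conjugation by an element of $V$.
\end{lemma}

\begin{proof}
The group $V$ is generated by the toral involutions of $P$. So it is $\Aut_\F(P)$-invariant, and every morphism carries it into $K$. We may therefore transport $(P,V,\gamma)$ to make $P$ fully normalized. By (F4), $\gamma=c_{vd}$ with $v\in V$ and $d\in D$. Then $[d,P]\le V\cap D=1$.
\end{proof}

\section{The root datum of a $2$-local compact group}\label{sec:roots}

A \emph{witness} for $A\le T$ is an element $x\in S\setminus T$ such that $\langle A,x\rangle$ is toral. Call $A$ \emph{singular} if some $W$-conjugate of $A$ has a witness. By (F1), a fully centralized singular subgroup has a witness itself. A \emph{root kernel} is a maximal singular subgroup.

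\begin{lemma}\label{kernels}
\textup{(a)} Every singular subgroup lies in a root kernel. If there are no root kernels, then $\F=N_\F(T)$.

\textup{(b)} Let $B\le T$ be fully normalized. The root kernels of $N_\F(B)$ are the root kernels of $\F$ containing $B$, and those of $N_\F(B)/B$ are their images.
\end{lemma}

\begin{proof}
(a) Let $A'$ be a singular overgroup of $A$ of the largest possible rank, and let $x$ be a witness for $w(A')$, where $w\in W$. By (F3), $x$ is also a witness for $w(A')C_T(x)_0$. Hence $C_T(x)_0\le w(A')\le C_T(x)$. This leaves finitely many possibilities for $A'$, and a maximal one is a root kernel. If there are no root kernels, then $1$ has no witness, so $T$ is strongly closed and Lemma~\ref{closed} applies.

(b) A witness for $A$ in $N_\F(B)$ is also one for $AB$, so the root kernels of $N_\F(B)$ contain $B$. Let $B\le A\le T$. Clearly $A$ is singular in $N_\F(B)$ if and only if $A/B$ is singular in $N_\F(B)/B$, and then $A$ is singular in $\F$. Conversely let $A$ be singular in $\F$. As $B$ is fully centralized, some $C_W(B)$-conjugate $A'$ of $A$ is fully centralized, and so has a witness $x$. By (F3) there is a morphism $\langle A',x\rangle\to T$ which is the identity on $A'$. It lies in $N_\F(B)$.
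\end{proof}

The \emph{small} subgroups of $D_{2^\infty}$ are its four-subgroups, and those of $Q_{2^\infty}$ are its quaternion subgroups of order $8$. In either group, the pairs consisting of a small subgroup and one of its automorphisms of order three form a single conjugacy class.

A \emph{root pair} for a root kernel $H$ is a pair $(K,D)$ of commuting subgroups of $S$ such that
\begin{itemize}
\item $K\cong D_{2^\infty}$ or $Q_{2^\infty}$, and $D\cap T=H$;
\item for some small $Q\le K$ there is $\rho\in\Aut_\F(QD)$ of order three with $\rho(Q)=Q$ and $C_{QD}(\rho)=D$.
\end{itemize}
In that case $K\cap D=K\cap H=C_Q(\rho)$, and $KD/H=KH/H\times D/H$ with $KH/H\cong D_{2^\infty}$.

We use two consequences of Maschke's theorem. A reflection $\sigma\in W$ is determined by its hyperplane, and also by $T_\sigma=[T,\sigma]$. And $C_W(B)$ acts faithfully on $T/B$ for every $B\le T$.

\begin{prop}\label{rankone}
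Let $H$ be a root kernel. Then $T/H$ has rank one and $C_W(H)$ is generated by a reflection $\sigma$. If $\sigma\in W_S$, there is a root pair $(K,D)$ for $H$ with $KD=N_S(H)$, and every root pair $(K',D')$ for $H$ satisfies $K'=K$ and $D'\le D$.
\end{prop}

\begin{proof}
\emph{Step 1: existence when $H=1$.}
If $x\notin T$ is toral, then $\langle x\rangle\cap T$ and $C_T(x)_0$ are singular, hence trivial. So there is a toral involution $x\notin T$, and every such involution inverts $T$. Choose a morphism $\chi\colon C_S(x)\to S$ with $\chi(x)\in T$. Each involution $v\in T$ commutes with $x$, and $\chi(v)\notin T$, since otherwise $x$ is a witness for $\langle v\rangle$. So each $\chi(v)$ inverts $T$. The three involutions of a four-group cannot all invert $T$, so $T$ has rank one. Let $z$ be its involution.

Now $W=\{\pm1\}$, so the square of a toral element centralizes $T$ and lies in $T$. Thus every toral element outside $T$ is an involution inverting $T$, and its coset modulo $T$ is a single $T$-conjugacy class.

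Suppose there are two such cosets. They generate a dihedral $2$-subgroup of $S/T$, so there are two distinct such cosets $xT$ and $yT$ which commute. Multiplying $y$ by an element of $T$, we can assume $[x,y]=1$. With $\chi$ as above, $\chi(x)=z$. So $\chi(z)$, $\chi(y)$ and $\chi(yz)$ are toral involutions outside $T$, and all invert $T$. This is impossible.

Hence the toral elements form a strongly closed subgroup $K=T\langle x\rangle\cong D_{2^\infty}$. Put $V=\langle x,z\rangle$ and $P=C_S(x)=C_S(V)$, so that $S=TP$. After composing $\chi$ with a conjugation by $T$ we have $\chi(V)=V$, and so $\chi\in\Aut_\F(P)$. Let $a\in T$ have order $4$. Then $c_a$ and $\chi^{-1}c_a\chi$ fix pointwise subgroups of index two in $P$, which meet $V$ in $\langle z\rangle$ and $\langle x\rangle$ respectively. Let $D$ be the intersection of these subgroups. Then
\begin{equation}\label{split}
P=V\times D,\qquad S=K\times D,\qquad\langle c_a,\chi^{-1}c_a\chi\rangle=\Aut(V)\times1.
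\end{equation}

\emph{Step 2: existence when $H$ is fully normalized.}
Root pairs for $H$ in $\F$ and in $N_\F(H)$ are the same, so assume $\F=N_\F(H)$. By Lemma~\ref{kernels}, Step 1 applies to $\F/H$. It gives subgroups $\bar K,\bar P,\bar D,V$ of $\bar S=S/H$. Let $P,D,R$ be the preimages of $\bar P,\bar D,V$. The preimage of each subgroup of order two in $V$ is toral, hence abelian, so $H\le Z(R)$. Thus the elements of $R\setminus T$ fix $H$ and invert $T/H$. They induce a reflection $\sigma$, which generates $C_W(H)$ and so is central in $W$. Note that $T=T_\sigma H$. Choose $a\in T_\sigma$ of order $4$ modulo $H$.

Since $\bar K$ is strongly closed, all conjugates of $R$ or $P$ are $T$-conjugates. So both groups are fully normalized. Let $\Lambda\le\Aut_\F(P)$ consist of the automorphisms which are trivial on $H$ and induce an element of $\Aut(V)\times1$ on $\bar P$. It contains $c_a$, and it maps onto $\Aut(V)$ by \eqref{split}. By (F4) the kernel $\Lambda_0$ lies in $\Aut_S(P)$. As $C_{\bar S}(V)=\bar P$, it lies in $\Inn(P)$.

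Take $\rho\in\Lambda$ of order three, and put $Q=[P,\rho]\le R$. Then $C_P(\rho)=D$ and $Q=[Q,\rho]$. So $\rho$ has no nontrivial fixed points on $Q/[Q,Q]$, and $Q\cap H=[Q,Q]$. This subgroup is central in $Q$ with quotient $V$, so has order at most two. Hence $Q$ is a four-group or $Q_8$.

The subgroups of order three in $\Lambda$ are $\Lambda_0$-conjugate, and $Q\trianglelefteq P$. Hence $a$ normalizes $Q$. For $q\in Q\setminus T$ we get $a^2=aqa^{-1}q^{-1}\in Q$, so $Q=\langle a^2,q\rangle$. Therefore $K=T_\sigma\langle q\rangle$ is dihedral or quaternion, with $Q$ as a small subgroup. The $2$-group $D$ acts on $Q$ commuting with $\rho$, so acts trivially. It normalizes $T_\sigma$ and centralizes $T/H$, so centralizes $T_\sigma$. Thus $(K,D)$ is a root pair with $KD=S$.

\emph{Step 3: uniqueness when $H$ is fully normalized.}
Let $(K',D')$ be a root pair, with associated $Q'$ and $\rho'$. The elements of $\bar K'$ are toral, so $\bar K'=\bar K$. After conjugating $(Q',\rho')$ in $K'$, we may assume that $\bar Q'=V$ and that $\rho$ and $\rho'$ agree on $V$. By Lemma~\ref{rigid} they then agree on $V\times\bar D'\le\bar P$, so $D'\le D$. On $R$, the automorphism $\rho^{-1}\rho'$ is trivial on $H$ and $R/H$. By (F4) it is conjugation by an element of $S$, so it preserves $Q=K\cap R$. Hence $\rho'(Q)=Q$, and $Q'=[R,\rho']=[QH,\rho']=Q$. Finally $\sigma$ inverts $K'_0$, so $K'_0=T_\sigma$ and $K'=K$.

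\emph{Step 4: the general case.}
Choose a morphism $\chi\colon N_S(H)\to N_S(H')$ with $H'=\chi(H)$ fully normalized. The first assertion follows at once. If $\sigma\in W_S$, then $C_S(H)$ and $C_S(H')$ both contain $C_S(T)$ with index two. So the image of $\chi$ contains $C_S(H')$, and with it the first member of the root pair for $H'$. The preimage of that pair under $\chi$ has the required properties.
\end{proof}

A root kernel with reflection $\sigma$ contains $C_T(\sigma)_0$, and the subgroups of $T/C_T(\sigma)_0\cong\Z/2^\infty$ are totally ordered. So $\sigma$ determines the root kernel, which we call $H_\sigma$. Let $\Sigma$ be the set of reflections which arise, and put $\Sigma_S=\Sigma\cap W_S$ and $W^0=\langle\Sigma\rangle\trianglelefteq W$.

In a finite reflection group, a generating set of reflections meets every conjugacy class of reflections. Indeed, the action on the product of the linear forms belonging to one class is a character which is nontrivial on just the reflections in that class. Hence $\Sigma$ is the set of all reflections of $W^0$.

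Choose an epimorphism $\beta_\sigma\colon T\to\Z/2^\infty$ with kernel $H_\sigma$. It is unique up to a unit in $\Z_2$. There is then a unique $b_\sigma\in L=\Hom(\Z/2^\infty,T)$ with
$$\sigma(t)=t\cdot b_\sigma(\beta_\sigma(t))\qquad(t\in T).$$
It has image $T_\sigma$, and $\beta_\sigma b_\sigma=-2$. We define $\D_\F=(W^0,L,\{\Z_2b_\sigma\})$. This is a root datum, and $W$ acts on it by automorphisms.

For $\sigma\in\Sigma_S$, let $(K_\sigma,D_\sigma)$ be the pair in Proposition~\ref{rankone}. Its product $S_\sigma=N_S(H_\sigma)$ consists of the elements of $S$ whose action on $T$ commutes with $\sigma$. Since $K_\sigma\cap H_\sigma=\langle b_\sigma(\frac12)\rangle$, we have
\begin{equation}\label{square}
q^2=b_\sigma(\tfrac12)\qquad\text{for all }q\in K_\sigma\setminus T.
\end{equation}
Each automorphism of order three of a small $Q\le K_\sigma$, extended by the identity on $D_\sigma$, lies in $\Aut_\F(QD_\sigma)$. We call these the \emph{rank one automorphisms} for $\sigma$.

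\begin{cor}[Naturality]\label{nat}
Let $\sigma\in\Sigma_S$.

\textup{(a)} Let $\phi\colon R\to S$ be a morphism with $TK_\sigma\le R\le S_\sigma$, and put $\tau=\phi\sigma\phi^{-1}$. Then $\phi(K_\sigma)=K_\tau$ and $\phi(D_\sigma\cap R)=D_\tau\cap\phi(R)$.

\textup{(b)} If $B\le H_\sigma$ is fully normalized, the pair attached to $\sigma$ in $N_\F(B)$ is $(K_\sigma,N_{D_\sigma}(B))$, and the pair in $N_\F(B)/B$ is its image.
\end{cor}

\begin{proof}
In (a), $\phi$ and $\phi^{-1}$ carry root pairs to root pairs. In (b), the stated pairs are root pairs whose product is the whole normalizer of the root kernel. Both parts now follow from the uniqueness in Proposition~\ref{rankone}.
\end{proof}

Call $\sigma\in\Sigma$ \emph{real} for $y\in S$ if $y$ inverts $T_\sigma$. Then $c_y$ commutes with $\sigma$.

\begin{lemma}\label{real}
\textup{(a)} If $\sigma\in\Sigma_S$ is real for $y$, some rank one automorphism for $\sigma$ carries $y$ to an element $y'\in K_\sigma y\setminus D_\sigma$ acting on $T$ as $\sigma c_y$. In particular $\rk C_T(y')>\rk C_T(y)$.

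\textup{(b)} If $x\notin T$ is a toral involution, some $\sigma\in\Sigma$ is real for $x$. If $C_T(x)_0$ is fully centralized, we can take $\sigma\in\Sigma_S$.
\end{lemma}

\begin{proof}
(a) Write $y=qd$ with $q\in K_\sigma\setminus T$ and $d\in D_\sigma$. Some rank one automorphism carries $q$ into $T_\sigma\setminus H_\sigma$.

(b) The subgroup $U=C_T(x)_0$ is singular, so lies in some $H_\sigma$. The subspace of $L\otimes\Q$ corresponding to $U$ has a $C_W(U)$-invariant complement. This complement contains $b_\sigma$, and $x$ acts on it by $-1$. If $U$ is fully centralized, we can first conjugate $\sigma$ into $W_S$ by an element of $C_W(U)$.
\end{proof}

For $\cO\subseteq\Sigma$ put $H_\cO=\bigcap_{\sigma\in\cO}H_\sigma$, with $H_\emptyset=T$. Put $Z=H_\Sigma$.

\begin{lemma}\label{center}
The subgroup $Z$ is normal in $\F$.
\end{lemma}

\begin{proof}
By Lemma~\ref{closed} it suffices to show that the $2^k$-torsion of $Z$ is strongly closed for every $k$. By induction, Lemma~\ref{closed} and Lemma~\ref{kernels}(b), we may divide out the $2^{k-1}$-torsion and take $k=1$. Since $Z$ is $W$-invariant, a conjugate of an involution of $Z$ which lies in $T$ lies in $Z$. Suppose some such conjugate $x$ lies outside $T$, and choose it with $\rk C_T(x)$ maximal. By (F1) we may assume $C_T(x)_0$ is fully centralized. Lemma~\ref{real} gives $\sigma\in\Sigma_S$ and a conjugate $x'\notin H_\sigma$ with $\rk C_T(x')>\rk C_T(x)$. Then $x'\in T$, so $x'\in Z\le H_\sigma$, a contradiction.
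\end{proof}

\section{Cayley automorphisms and the generation theorem}\label{sec:gen}

For distinct $\sigma,\tau\in\Sigma$ put $n_{\sigma\tau}=\beta_\sigma b_\tau\in\Z_2$. If $\sigma$ and $\tau$ commute, then $\sigma$ fixes $b_\tau$, so $n_{\sigma\tau}=0$ and $T_\tau\le H_\sigma$. Otherwise $\sigma\tau$ has order at least three. It acts faithfully on the plane spanned by $b_\sigma$ and $b_\tau$, with determinant $1$ and trace $n_{\sigma\tau}n_{\tau\sigma}-2$. Its eigenvalues are roots of unity of degree at most two over $\Q_2$. Hence for noncommuting $\sigma$ and $\tau$,
\begin{equation}\label{cartan}
n_{\sigma\tau}n_{\tau\sigma}=1,\ 2\text{ or }3,\quad\text{and }\sigma\tau\text{ has order }3,\ 4\text{ or }6\text{ respectively.}
\end{equation}

Call $\cO\subseteq\Sigma$ \emph{strongly orthogonal} if its elements commute and $H_\cO\not\le H_\nu$ for all $\nu\in\Sigma\setminus\cO$. This property depends only on the root datum.

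\begin{lemma}\label{pair}
If $\sigma,\tau\in\Sigma_S$ are distinct and $\{\sigma,\tau\}$ is strongly orthogonal, then $K_\tau\le D_\sigma$.
\end{lemma}

\begin{proof}
We have $T_\tau\le H_\sigma\le D_\sigma$. Let $q\in K_\tau\setminus T$. It lies in $K_\sigma D_\sigma$ and centralizes $T_\sigma$, so $y=qh\in D_\sigma$ for some $h\in T_\sigma$. Suppose $h\notin H_\sigma$. Put $B=H_\sigma\cap H_\tau$ and $A=\langle B,y\rangle\le D_\sigma$. A rank one automorphism for $\tau$ carries $A$ to $A'=\langle B,h'h\rangle$ with $h'\in T_\tau\setminus H_\tau$. This subgroup contains $B$ and lies in neither $H_\sigma$ nor $H_\tau$, so it is not singular.

Choose a morphism $\chi\colon N_S(A)\to S$ with $\chi(A)\le T$, and let $q'\in K_\sigma\setminus T$. A rank one automorphism for $\sigma$ carries $\langle A,q'\rangle$ into $AT_\sigma$, which $\chi$ maps into $T$. Also $\chi(q')\notin T$, because it inverts $\chi(T_\sigma)$. So $\chi(q')$ is a witness for $\chi(A)$, which is $W$-conjugate to $A'$. This is a contradiction.
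\end{proof}

A subset $\cO'$ of a strongly orthogonal set $\cO$ is strongly orthogonal, because $T_\nu\le H_{\cO'}$ for $\nu\in\cO\setminus\cO'$. So Lemma~\ref{pair} applies to any two members of $\cO\subseteq\Sigma_S$.

\begin{defn}\label{cayleydef}
Let $\cO\subseteq\Sigma_S$ be nonempty and strongly orthogonal. Choose small subgroups $Q_\sigma\le K_\sigma$ for $\sigma\in\cO$, and let $Q$ be their product. Let $Y\le S$ be a subgroup which contains $H_\cO$, permutes the $Q_\sigma$ by conjugation, and satisfies $Y\cap S_\sigma\le D_\sigma$ for all $\sigma\in\cO$. A \emph{Cayley automorphism} of type $\cO$ is an automorphism of such a group $QY$ which is the identity on $Y$ and restricts to an automorphism of order three of each $Q_\sigma$.
\end{defn}

The definition does not require these automorphisms to lie in $\F$. We now show that they do.

\begin{prop}\label{comm}
Suppose $\Sigma$ is nonempty and its elements commute. Then $\Sigma=\Sigma_S$, and the following hold, with bars denoting images modulo $Z$.

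\textup{(a)} Let $x\in\bar S$ be a toral involution inverting $\bar T$, and let $P$ be the preimage of $C_{\bar S}(x)$. Then some Cayley automorphism $\rho\in\Aut_\F(P)$ satisfies $\bar\rho(x)\in\bar T$.

\textup{(b)} Every Cayley automorphism of type $\Sigma$ lies in $\F$.
\end{prop}

\begin{proof}
The normal $2$-subgroup $W^0$ of $W$ lies in $W_S$, and $\Sigma$ is strongly orthogonal. The $\beta_\sigma$ show that $\bar T=\prod\bar T_\sigma$. We have $\bar S_\sigma=\bar K_\sigma\times\bar D_\sigma$ with $\bar K_\sigma\cong D_{2^\infty}$. By Lemma~\ref{pair}, the $\bar K_\sigma$ generate their direct product $\bar K$, and $\bigcap\bar S_\sigma=\bar K\times\bar D$, where $\bar D=\bigcap\bar D_\sigma$. Both $\bar K$ and $\bar D$ are normal in $\bar S$. Let $z_\sigma$ be the involution of $\bar T_\sigma$, and put $z=\prod z_\sigma\in Z(\bar S)$.

The moves in Lemma~\ref{real}(a), applied in $\F/Z$, preserve cosets of $\bar K$. Repeated moves carry any toral involution, and any element of $\bar K$, into $\bar T$. So the toral involutions of $\bar S$ are the involutions of $\bar K$. An element centralizing all the $z_\sigma$ lies in $\bar K\times\bar D$. Hence Lemma~\ref{rigid} applies to $\F/Z$.

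Choose any rank one automorphisms $\rho_\sigma\in\Aut_\F(Q_\sigma D_\sigma)$, one for each $\sigma$. Put
$$Q=\prod Q_\sigma,\quad R=QZ,\quad V_\sigma=\bar Q_\sigma,\quad V=\bar R,\quad x_\sigma=\bar\rho_\sigma^{-1}(z_\sigma),\quad x=\prod x_\sigma.$$
Every $x$ as in (a) arises in this way. Let $P$ be the preimage of $C_{\bar S}(x)$. Then $\bar P\cap\bar K=V$. The group $P$ permutes the pairs $(x_\sigma,z_\sigma)$, and hence the groups $Q_\sigma=K_\sigma\cap R$.

\emph{Construction of $\rho$.}
Let $\rho_0\in\Aut_\F(R)$ be the product of the restrictions of the $\rho_\sigma$. For $y\in P$, the automorphism $c_y\rho_0c_y^{-1}$ is trivial on $Z$, preserves each $Q_\sigma$, and agrees with $\rho_0$ on $V$. So it differs from $\rho_0$ by an element of $\Aut_Q(R)$. Hence $\rho_0$ normalizes $\Aut_P(R)$.

Every conjugate of $V$ is an elementary abelian subgroup of $\bar K$ of maximal rank, so is a $\bar T$-conjugate. Thus $R$ is fully centralized, and $\rho_0$ extends to a morphism $g\colon P\to S$. Since $\bar P$ centralizes $xz$ and $\bar g(xz)=x$, we have $g\in\Aut_\F(P)$.

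Choose $a_\sigma\in N_{K_\sigma}(Q_\sigma)$ conjugating $\rho_\sigma$ to its inverse, and put $a=\prod a_\sigma$. The groups $N_{K_\sigma}(Q_\sigma)/Q_\sigma$ have order two and are permuted by $P$, so $[a,P]\le Q$. Thus $g^{-1}c_agc_a^{-1}$ is trivial on $P/Q$ and restricts to $\rho_0$ on $R$. Let $\rho$ be its odd part. It has the same two properties, and $\rho^3=1$ by (F4). Put $Y=C_P(\rho)$, so that $Z\le Y$ and $P=QY$.

\emph{Proof of \textup{(a)}.}
We have $\bar\rho(x)=z$, and it remains to show that $Y\cap S_\sigma\le D_\sigma$. Both $\bar\rho$ and $\bar\rho_\sigma$ act on
$$\bar P\cap\bar S_\sigma=V_\sigma\times(\bar P\cap\bar D_\sigma),$$
and their commutator is trivial on $V$ and modulo $V$. By Lemma~\ref{rigid} it is conjugation by an element of $V$. So by Sylow's theorem $\bar\rho\langle\bar\rho_\sigma\rangle\bar\rho^{-1}$ is $V$-conjugate to $\langle\bar\rho_\sigma\rangle$. The fixed subgroup $\bar P\cap\bar D_\sigma$ of $\bar\rho_\sigma$ is normalized by $V$, so it is preserved by $\bar\rho$. As $\bar\rho$ preserves $V_\sigma$ and has no nontrivial fixed points there, $Y\cap S_\sigma\le D_\sigma$.

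\emph{Proof of \textup{(b)}.}
Let $\rho'$ be a Cayley automorphism of $P'=QY'$, and carry out the construction with $\rho_\sigma|_{Q_\sigma}=\rho'|_{Q_\sigma}$. The action of $Y'$ commutes with $\rho'$, so $Y'$ permutes the $x_\sigma$ and $P'\le P$. The groups $\bar Y'$ and $\bar Y\cap\bar P'$ are complements to $V$ in $\bar P'$, so they differ by a cocycle $f\colon\bar Y'\to V=\bigoplus V_\sigma$. Both complements meet $\bar S_\sigma$ inside $\bar D_\sigma$. So the $V_\sigma$-component of $f$ vanishes on the stabilizer $\bar Y'\cap\bar S_\sigma$ of $V_\sigma$. By Shapiro's lemma $f$ is a coboundary. After conjugating $\rho$ by an element of $Q$, we may therefore assume that $\rho$ is the identity on $Y'$.

The automorphisms $\rho$ and $\rho'$ still agree on $V$. If $Q_\sigma$ is abelian, put $v_\sigma=1$. Otherwise there is a unique $v_\sigma\in V_\sigma=\Inn(Q_\sigma)$ conjugating $\rho|_{Q_\sigma}$ to $\rho'|_{Q_\sigma}$. By uniqueness $Y'$ fixes $\prod v_\sigma$, so a lift $v\in Q$ of this element normalizes $Y'$. Then $\rho'=c_v\rho c_v^{-1}$ on $P'$, and so $\rho'$ lies in $\F$.
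\end{proof}

\begin{cor}\label{inF}
For any $\F$, all Cayley automorphisms lie in $\F$.
\end{cor}

\begin{proof}
Consider one of type $\cO$. The group $N_S(H_\cO)$ contains its domain, $T$, and the $K_\sigma$ for $\sigma\in\cO$. By (F1) and naturality we may assume $H_\cO$ is fully normalized. The set of reflections attached to $N_\F(H_\cO)$ is $\cO$, by Lemma~\ref{kernels}(b). Apply Proposition~\ref{comm}(b) to this system.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{gen}]
Let $\E\subseteq\F$ be generated by $N_\F(T)$ and the Cayley automorphisms. We prove $\E=\F$ by induction on $|\Sigma|$. By Lemma~\ref{kernels}(a) we may assume $\Sigma\ne\emptyset$. Bars denote images modulo $Z$.

Let $Z<B\le T$ with $B$ fully normalized. Then $N_\F(B)$ has fewer root kernels than $\F$. By Lemma~\ref{kernels}(b) and naturality, its Cayley automorphisms are Cayley automorphisms of $\F$. So by induction
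\begin{equation}\label{local}
N_\F(B)\subseteq\E.
\end{equation}
Fix $Z<B_1\le T$ such that $\bar B_1$ has order two and is central in $\bar S$.

\emph{Claim. If $A\ge Z$ is toral and $\bar A=\langle x\rangle$ has order two, then some morphism $N_S(A)\to S$ in $\E$ carries $A$ into $T$.}

Suppose first that $x$ does not invert $\bar T$. Let $B>Z$ be the preimage of $C_{\bar T}(x)_0$. Then $N_S(A)\le N_S(B)$. After applying a morphism of $N_\F(T)$ we may assume $B$ is fully normalized. By (F3), applied to $\F/Z$ and to $\F$, there is a morphism $AB\to T$ which is the identity on $B$. So $A$ is toral in $N_\F(B)$. The claim follows from \eqref{local} and (F3) for $N_\F(B)$.

Suppose now that $x$ inverts $\bar T$. If the elements of $\Sigma$ commute, the claim is Proposition~\ref{comm}(a). If not, \eqref{cartan} gives $\sigma,\tau$ with $n_{\sigma\tau}$ odd. The three roots $\beta_\sigma$, $\beta_\tau$ and $\beta_\sigma\circ\tau=\beta_\sigma+n_{\sigma\tau}\beta_\tau$ cannot all be nonzero on $\bar B_1\cong\Z/2$. So $N_\F(B_1)$, which is a fusion system over $S$, has a root kernel. We may take the corresponding reflection in $W_S$. By Lemma~\ref{real}(a), $x$ is conjugate in $N_\F(B_1)/Z$ to an element with infinite centralizer. Hence a fully normalized $N_\F(B_1)$-conjugate of $A$ does not invert $\bar T$. By (F1) and \eqref{local} we are reduced to the first case. This proves the claim.

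Let $P$ be centric radical and $\phi\in\Aut_\F(P)$. By Lemmas~\ref{closed} and~\ref{center}, $B_1\trianglelefteq P$. The claim, applied to $\phi(B_1)$, gives $\chi\colon P\to S$ in $\E$ with $\chi\phi(B_1)\le T$. By (F1) some morphism $\psi\colon N_S(\chi\phi(B_1))\to S$ carries $\chi\phi(B_1)$ to $B_1$. Then $\psi$ lies in $N_\F(T)$ and $\psi\chi\phi$ lies in $N_\F(B_1)$. So $\phi$ lies in $\E$, and $\E=\F$ by (F2).

Finally, the root kernels are the $W$-conjugates of the groups $D_\sigma\cap T$. So $W$ and the pairs $(K_\sigma,D_\sigma)$ determine the Cayley automorphisms.
\end{proof}

\section{The maximal torus normalizer}\label{sec:N}

The subgroup $C=C_S(T)$ is centric and normal in $S$. Put $M=\Aut_\cL(C)\ge S$. By the extension axiom $M$ maps onto $W$. By (F5), conjugation in $M$ between subgroups of $S$ gives morphisms of $\F$. For $\sigma\in\Sigma_S$ we have $C\le S_\sigma$, so $[K_\sigma,C]\le K_\sigma\cap C=T_\sigma$. Let $\mathcal A$ be the set of centric subgroups $A$ with $T\le A\le C$. It is closed under conjugacy, and $K_\sigma$ normalizes each of its members.

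\begin{lemma}\label{link}
Let $A,A'\in\mathcal A$ with $A'$ fully normalized. If $\psi\in\Iso_\cL(A,A')$ conjugates $\sigma\in\Sigma_S$ to $\tau\in\Sigma_S$, then $\psi K_\sigma\psi^{-1}=K_\tau$.
\end{lemma}

\begin{proof}
By (F4) and (F5), the elements of $\Aut_\cL(A')$ acting trivially on $T$ and $A'/T$ form a normal $2$-subgroup, which therefore lies in $N_S(A')$. It contains $\psi q\psi^{-1}q'$ for all $q\in K_\sigma\setminus T$ and $q'\in K_\tau\setminus T$. So $\psi$ conjugates $AK_\sigma$ into $N_S(A')$. By (F5) this conjugation is a morphism of $\F$, and naturality applies.
\end{proof}

Taking $A=A'=C$, we see that the family $\{K_\sigma\}$ extends uniquely to an $M$-equivariant family of \emph{root subgroups} $K_\sigma\le M$, indexed by all of $\Sigma$. Put
$$N=\langle T,K_\sigma:\sigma\in\Sigma\rangle\trianglelefteq M,\qquad S^0=S\cap N.$$
Then $[N,C]\le T$, and $S^0$ has odd index in $N$.

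\begin{lemma}\label{braid}
Let $\sigma,\tau\in\Sigma$ be distinct, and either noncommuting or strongly orthogonal. Let $m$ be the order of $\sigma\tau$. Then for $q\in K_\sigma\setminus T$ and $q'\in K_\tau\setminus T$ we have $qq'q\cdots=q'qq'\cdots$, with $m$ factors on each side.
\end{lemma}

\begin{proof}
In the strongly orthogonal case, conjugate $\sigma$ and $\tau$ into $W_S$ and use Lemma~\ref{pair}. Otherwise, call the two sides $u$ and $u'$, and write $u=qw$. Then $u'=wq''$ with $q''\in\{q,q'\}$, and $wq''w^{-1}$ acts on $T$ as $\sigma$. By equivariance $wq''w^{-1}\in K_\sigma$, so $uu'^{-1}\in T_\sigma$. By symmetry $uu'^{-1}\in T_\tau$.

It remains to show $T_\sigma\cap T_\tau=1$. By \eqref{cartan} we may assume $n_{\sigma\tau}$ is odd. Then $j=b_\tau(\frac12)$ is the involution of $T_\tau$, with $\beta_\sigma(j)\ne0$ and $\beta_\tau(j)=0$. If $j\in T_\sigma$, then $\beta_\sigma b_\sigma=-2$ forces $j=b_\sigma(\pm\frac14)$. Then $4$ divides $n_{\tau\sigma}$, contradicting \eqref{cartan}.
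\end{proof}

Let $\F'$ be a second $2$-local compact group, and mark its invariants with primes. An isomorphism $N\to N'$ is \emph{admissible} if its restriction to $T$ gives an isomorphism $\D_\F\to\D_{\F'}$ and it carries root subgroups to root subgroups.

\begin{prop}\label{tits}
We have $N/T=W^0$. Every isomorphism $\D_\F\to\D_{\F'}$ extends to an admissible isomorphism $N\to N'$, unique up to conjugation by $T$.
\end{prop}

\begin{proof}
By \cite{CE74}, the reflection group $W^0$ on $L\otimes\Q$ is a product of irreducible Weyl groups and copies of the Shephard--Todd group $G_{24}$. By \cite{ST54,Cox57}, the latter is generated by three reflections with defining relations
$$r_i^2=(r_1r_2)^4=(r_2r_3)^4=(r_1r_3)^3=(r_1r_2r_1\cdot r_3)^3=1,$$
the exponents being the actual orders. Let $\sigma_1,\dots,\sigma_l$ consist of such generators for each factor $G_{24}$ and of simple reflections for the other factors. Their roots are linearly independent. If two of them commute, no further reflection of $W^0$ fixes the intersection of their hyperplanes, so they are strongly orthogonal.

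Let $\tilde N$ be the group generated by the group $T$ and symbols $q_1,\dots,q_l$, subject to these relations:
\begin{itemize}
\item $q_itq_i^{-1}=\sigma_i(t)$ for $t\in T$, and $q_i^2=b_{\sigma_i}(\frac12)$;
\item for $i\ne j$, the braid relation between $q_i$ and $q_j$ whose length is the order of $\sigma_i\sigma_j$;
\item for each factor $G_{24}$, with $r_1,r_2,r_3$ indexed by $i,j,k$, the braid relation of length three between $q_iq_jq_i^{-1}$ and $q_k$.
\end{itemize}
The image of $T$ is normal in $\tilde N$, with quotient $W^0$. By \eqref{square} and Lemma~\ref{braid}, any choice of elements $q_i\in K_{\sigma_i}\setminus T$ defines a homomorphism $\tilde N\to N$. It is injective, because it is the identity on $T$ and $W^0$ acts faithfully on $T$. It is surjective, because every $\sigma\in\Sigma$ is $W^0$-conjugate to some $\sigma_i$. The root subgroups are the conjugates of the groups $T_{\sigma_i}\langle q_i\rangle$. This description uses only the root datum, which proves everything but uniqueness.

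An admissible automorphism which is the identity on $T$ sends $q_i$ to $t_iq_i$ with $t_i\in T_{\sigma_i}$. Since the $\beta_{\sigma_i}$ are linearly independent, some $t\in T$ satisfies $t\sigma_i(t)^{-1}=t_i$ for all $i$. The automorphism is then $c_t$.
\end{proof}

When $K_\sigma$ is dihedral, $D_\sigma$ is smaller than the centralizer of $K_\sigma$ in $S$. To show that admissible isomorphisms respect $D_\sigma$, we need the converse of Lemma~\ref{pair}.

\begin{lemma}\label{converse}
If $\sigma,\tau\in\Sigma_S$ are distinct and commute, and $K_\tau\le D_\sigma$, then $\{\sigma,\tau\}$ is strongly orthogonal.
\end{lemma}

\begin{proof}
Let bars denote images modulo $B=H_\sigma\cap H_\tau$. The pair $(\beta_\sigma,\beta_\tau)$ identifies $\bar T=\bar T_\sigma\times\bar T_\tau$ with $(\Z/2^\infty)^2$. Its involutions are $z_\sigma\in\bar T_\sigma$, $z_\tau\in\bar T_\tau$ and $z=z_\sigma z_\tau$.

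Suppose $B\le H_\nu$ with $\nu\in\Sigma\setminus\{\sigma,\tau\}$. Then $\beta_\nu=m\beta_\sigma+m'\beta_\tau$ with $m,m'\in\Z_2$ nonzero. As $n_{\nu\sigma}=-2m$, \eqref{cartan} shows that $m$ is a unit and $\sigma\nu$ has order $4$. Likewise $m'$ is a unit. So $\bar H_\nu$ contains $z$, but neither $z_\sigma$ nor $z_\tau$. This holds for every such $\nu$, and in particular for $\nu'=\sigma\nu\sigma\ne\nu$. Thus the preimage of $\langle z\rangle$ lies in at least two root kernels, while those of $\langle z_\sigma\rangle$ and $\langle z_\tau\rangle$ each lie in only one. By (F3), no morphism fixing $B$ carries $z$ to $z_\sigma$ or $z_\tau$.

The elements $\nu'\nu=(\sigma\nu)^2$ and $\sigma\tau$ both invert $\bar T$, so they are equal. By naturality we may conjugate in $M$ and assume that the $2$-group $\langle\sigma,\nu\rangle$ lies in $W_S$. Let $x=qq'$ with $q\in K_\sigma\setminus T$ and $q'\in K_\tau\setminus T$. Since $q'\in D_\sigma$, rank one automorphisms for $\sigma$ and $\tau$ carry $\bar x$ to $z_\sigma\bar q'$ and then to $z$.

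On the other hand, apply Lemma~\ref{real}(a) with $\nu$ and then with $\nu'$. This carries $x$ to an element $x''\in N$ which centralizes $T$, so $x''\in T$. Both automorphisms used are the identity on the preimage of $\langle z\rangle$, and $\bar x\ne z$. So $\bar x''$ is $z_\sigma$ or $z_\tau$, a contradiction.
\end{proof}

Define $\F^0$ to be the fusion system over $S^0$ generated by conjugation in $N$ and by the Cayley automorphisms of subgroups of $S^0$. By Corollary~\ref{inF} it is a subsystem of $\F$.

\begin{prop}\label{compare}
An admissible isomorphism $N\to N'$ which carries $S^0$ to $S'^0$ is an isomorphism from $\F^0$ to $\F'^0$. In particular $\F^0\cong\F'^0$ whenever $\D_\F\cong\D_{\F'}$.
\end{prop}

\begin{proof}
The second statement follows from the first, Proposition~\ref{tits}, and Sylow's theorem in $W^0$. For the first, identify $N$ with $N'$. By Definition~\ref{cayleydef}, it suffices to show that $D_\sigma\cap S^0=D'_\sigma\cap S^0$ for each reflection $\sigma\in S^0/T$.

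These subgroups are the kernels of two projections $\pi,\pi'$ from $S^0\cap S_\sigma$ onto the direct factor $K_\sigma H_\sigma/H_\sigma\cong D_{2^\infty}$ of $(S^0\cap S_\sigma)/H_\sigma$. The projections differ by a homomorphism into the center of $D_{2^\infty}$ which vanishes on $TK_\sigma$. We view it as a homomorphism
$$\delta_\sigma\colon C_{S^0/T}(\sigma)\to\Z/2,\qquad\delta_\sigma(\sigma)=0.$$
Conjugation in $N$ gives morphisms of both $\F$ and $\F'$. So by naturality $\delta_{w\sigma w^{-1}}(wyw^{-1})=\delta_\sigma(y)$ for $w\in W^0$, whenever both sides are defined. We may therefore assume that $C_{S^0/T}(\sigma)$ is a Sylow $2$-subgroup of $C_{W^0}(\sigma)$. By the same formula and the focal subgroup theorem, $\delta_\sigma$ extends to $C_{W^0}(\sigma)$.

That group is the product of $\langle\sigma\rangle$ and the stabilizer of $b_\sigma$, so it is generated by reflections, by Steinberg's theorem \cite{Ste64}. Hence it suffices to show $\delta_\sigma(\tau)=0$ for each reflection $\tau\ne\sigma$ in $C_{S^0/T}(\sigma)$. Let $q\in K_\tau\setminus T$. It centralizes $T_\sigma$, and $q^2\in H_\sigma$. So $\pi(q)$ and $\pi'(q)$ lie in the center of $D_{2^\infty}$. By Lemmas~\ref{pair} and~\ref{converse}, each is trivial exactly when $\{\sigma,\tau\}$ is strongly orthogonal. Thus $\pi(q)=\pi'(q)$.
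\end{proof}

Let $\Theta$ be the group of automorphisms $c_n\circ\theta$ of $N$, where $n\in N$ and $\theta$ is an admissible automorphism with $\theta|_{S^0}\in\Aut_\F(S^0)$.

\begin{lemma}\label{theta}
Every morphism $\phi\colon P\to S$ of $N_\F(T)$ carries $P\cap S^0$ into $S^0$, and agrees on $P\cap S^0$ with an element of $\Theta$.
\end{lemma}

\begin{proof}
By (F2) we may assume that $P\ge T$ is centric radical in $\F$ and $\phi\in\Aut_\F(P)$. Put $A=P\cap C$. The normalizer of $P$ in $C_S(A)$ acts trivially on $A$ and $P/A$, so $C_S(A)\le P\cap C=A$ by (F4). The same holds for every conjugate of $P$, including one in which $A$ is fully normalized. Hence $A\in\mathcal A$.

Since $[N,C]\le T$, restriction embeds $N$ in $\Aut_\cL(A')$ for each $A'\in\mathcal A$, and there it meets $N_S(A')$ in $S^0$. Every element of $\Sigma$ is $N$-conjugate into $\Sigma_S$. So Lemma~\ref{link} shows that isomorphisms of $\cL$ onto fully normalized members of $\mathcal A$ permute the root subgroups. By composing with inverses, the same holds for all elements of $\Aut_\cL(A)$. They therefore act on $N$ by admissible automorphisms.

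By (F5), $\phi$ is conjugation by some $\psi\in\Aut_\cL(A)$. So it carries $P\cap S^0$ into $P\cap N\le S^0$. By Sylow's theorem $\psi=n\psi'$, where $n\in N$ and $\psi'$ normalizes $S^0$. By (F5), applied to $AS^0$, the element $\psi'$ induces an $\F$-automorphism of $S^0$.
\end{proof}

\section{Proof of the main theorem and its consequences}\label{sec:proofs}

\begin{lemma}\label{equal}
If $C_S(T)=T$ and $W=W^0$, then $\F^0=\F$.
\end{lemma}

\begin{proof}
Here $M/T=W$, so $N=M$ and $S^0=S$. By (F5), the morphisms of $N_\F(T)$ are conjugations in $M$. Apply Theorem~\ref{gen}.
\end{proof}

\begin{prop}\label{pcg}
If $X$ is a connected $2$-compact group, then $\F_X$ is connected, its root datum is the root datum $\D_X$ of $X$, and $\F_X^0=\F_X$.
\end{prop}

\begin{proof}
By \cite[\S10]{BLO07}, $T$ is the discrete maximal torus of $X$, $W$ is its Weyl group, and $S/T$ is a Sylow $2$-subgroup of $W$. In particular $C_S(T)=T$. Homotopy classes of maps $BP\to BX$ correspond to $\F_X$-conjugacy classes of homomorphisms $P\to S$ \cite[6.3]{BLO07}. An element of finite order in a $2$-compact group is conjugate into the maximal torus exactly when it lies in the identity component \cite[5.6, 8.11]{DW94}. So $\F_X$ is connected.

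Let $A\le T$ be fully centralized. By \cite[Thm.~7.6]{DW95}, in the form given in \cite[\S8]{AG09}, the centralizer $C_X(A)$ has Weyl group $C_W(A)$. Moreover the Weyl group $W_A$ of its identity component is generated by the reflections whose roots in $\D_X$ vanish on $A$. So $C_S(A)$ is a Sylow subgroup of $C_X(A)$, and the witnesses for $A$ are the elements of $C_S(A)\setminus T$ in the identity component. They exist exactly when $W_A$ has even order, that is, when some root vanishes on $A$. Hence the root kernels of $\F_X$ are the kernels of the roots of $\D_X$, and the two root data agree. Lemma~\ref{equal} gives $\F_X^0=\F_X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Choose $X=G^\wedge_2\times DI(4)^s$ with root datum $\D_\F$. By Propositions~\ref{compare} and~\ref{pcg},
\begin{equation}\label{identify}
\F^0\cong\F_X^0=\F_X.
\end{equation}
So $\F^0$ is saturated and connected, and $B\F^0\simeq BX$.

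\emph{Normality.}
A Cayley automorphism of $QY$ restricts to a Cayley automorphism of $QY\cap S^0=Q(Y\cap S^0)$. Together with Theorem~\ref{gen} and Lemma~\ref{theta}, this shows that $S^0$ is strongly closed. Since $\F^0$ is connected, $S^0$ is exactly the set of toral elements. The same facts show that each morphism between subgroups of $S^0$ is a composite of morphisms of $\F^0$ and restrictions of elements of $\Aut_\F(S^0)$. By Lemma~\ref{theta} and Proposition~\ref{compare}, $\Aut_\F(S^0)$ preserves $\F^0$. This gives the invariance and Frattini conditions.

No Cayley automorphism is defined on $T$. So each element of $\Aut_{\F^0}(S^0)$ is $c_n$ with $n\in N_N(S^0)$. Such an $n$ normalizes $C_S(S^0)=C_C(S^0)$, and $[n,C_S(S^0)]\le T\cap C_S(S^0)\le Z(S^0)$. This is the extension condition.

\emph{Minimality.}
Let $\E$ be normal in $\F$, over a subgroup containing $T$. That subgroup is strongly closed, so contains $S^0$. Let $P$ be fully normalized in $\F^0$. Then $\Aut_\E(P)\cap\Aut_{\F^0}(P)$ is normal in $\Aut_{\F^0}(P)$ and contains the Sylow subgroup $\Aut_{S^0}(P)$. By the Frattini argument, $\Aut_{\F^0}(P)$ is generated by morphisms of $\E$ and automorphisms which extend in $\F^0$ to $N_{S^0}(P)$. By (F2) and downward induction over the centric radical subgroups of $\F^0$, it suffices to show that each $\alpha\in\Aut_{\F^0}(S^0)$ of odd order lies in $\E$.

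The group $\Aut_\E(T)$ is normal in $W$ and contains $\Sigma_S$, so contains $W^0$. By the extension axiom for $\E$, the restriction $\alpha|_T$ extends to some $\alpha'\in\Aut_\E(S^0)$. Then $\alpha'^{-1}\alpha$ is trivial on $T$, hence on $S^0/T$, and so is a $2$-element. The image of $\alpha$ in $\Aut_\F(S^0)/\Aut_\E(S^0)$ is thus a $2$-element of odd order, and $\alpha$ lies in $\E$.

\emph{The case $\F^0=\F$.}
If $\F$ is connected, then $S=S^0$. So $C_S(T)=T$ and $W/W^0$ has odd order. If $W$ is also generated by reflections, then $W=W^0$, and Lemma~\ref{equal} applies. The converse follows from \eqref{identify}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{conn}]
The first statement is \eqref{identify}, which holds for every connected $2$-compact group $X$ with root datum $\D_\F$.

Let $\F$ be connected. As just seen, $S=S^0$ and $W/W^0\le\Out(\D_\F)$ has odd order. Let $\Delta$ be the group of admissible automorphisms of $N$ which preserve $S$ and restrict on $T$ to elements of $W$. By Lemma~\ref{theta}, every element of $\Aut_\F(S)$ comes from $\Delta$. Conversely, each element of $\Delta$ is conjugation by an element of $M$, by the uniqueness in Proposition~\ref{tits}. So the Frattini condition shows that $\F$ is generated by $\F^0$ and $\Delta$. By Propositions~\ref{tits} and~\ref{compare}, the pair $(\D_\F,W/W^0)$ therefore determines $\F$ up to isomorphism.

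Now let $(\D,\Gamma)$ be given, and let $W\le\Aut(\D)$ be the preimage of $\Gamma$. Choose $X$ with root datum $\D$, take $S$ and $N$ from $\F_X$, and define $\Delta$ as above. By Proposition~\ref{tits} and Sylow's theorem, $\Delta$ maps onto $\Gamma$, and the kernel consists of conjugations by elements of $N$. By Proposition~\ref{compare}, $\Delta$ preserves $\F_X$. So the composites $\phi\circ\delta$, with $\phi$ in $\F_X$ and $\delta\in\Delta$, form a fusion system $\F$ over $S$.

For each $P$, the group $\Aut_\F(P)/\Aut_{\F_X}(P)$ is a subquotient of $\Gamma$, so has odd order. Thus a subgroup which is fully normalized in $\F_X$ is fully automized in $\F$. It is also receptive in $\F$, since each $\delta$ is defined on all of $S$. The axiom on increasing unions passes from $\F_X$ to $\F$, because $\Gamma$ is finite. So $\F$ is saturated by \cite[Cor.~1.8]{BLO14}. It has Weyl group $W$ and the same toral subgroups as $\F_X$. Hence it is connected, with invariants $(\D,\Gamma)$.
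\end{proof}

\begin{proof}[Proof of Theorem~\ref{simple}]
Let $\F$ be simple with $S$ infinite. Then $\F=\F^0$ is the fusion system of some $G^\wedge_2\times DI(4)^s$. By Lemma~\ref{center}, the elements of order at most two in $Z$ form a finite normal subgroup of $\F$, so $Z=1$. Thus the center of $G$ is finite of odd order, and dividing it out does not change the fusion system. Then $G$ is a product of center-free simple groups. Each factor of $G^\wedge_2\times DI(4)^s$ gives a nontrivial normal subsystem, so there is only one factor.

Conversely let $\F$ be one of the systems listed. Then $\F=\F^0$, $Z=1$, and $W$ acts irreducibly on $L\otimes\Q$. Let $\E$ be a normal subsystem over $R\ne1$. As $\F$ is connected, $R\cap T$ contains an involution $t$. We have $t\notin H_\sigma$ for some $\sigma$, and after conjugating by $W$ we may assume $\sigma\in\Sigma_S$. Write $t=kd$ with $k\in T_\sigma$ and $d\in H_\sigma$. Then $k$ has order two modulo $H_\sigma$, so lies in every small subgroup of $K_\sigma$. A rank one automorphism carries $t$ to an element of $R$ acting on $T$ as $\sigma$. Since $R\trianglelefteq S$, we get $T_\sigma\le R$, and so $T\le R$ by irreducibility. By Theorem~\ref{main}, $\E\supseteq\F^0=\F$.
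\end{proof}

\end{document}
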